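\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Multiparameter Weyl chambers]{Multiparameter Weyl chambers and sharp rates in isotonic regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weyl chambers, Schl\"afli orthoschemes, tangent cones, statistical dimension, isotonic regression, metric entropy}
\subjclass[2020]{Primary: 60D05, 62G08. Secondary: 52A22, 41A46, 60G15}

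\begin{abstract}
For a box $Q\subset\Z^d$ we study the sets
\[
A(Q)=\{x\in\R^Q: x_p\ge x_q \text{ whenever } p\le q\}\quad\text{and}\quad K(Q)=A(Q)\cap[0,1]^Q,
\]
which for $d=1$ are a Weyl chamber and a Schl\"afli orthoscheme. By splitting the box into dyadic blocks, we determine the statistical dimension of $A(Q)$ up to constants for every box. For the cube of side $n$ it has order $(\log n)^{7/2}$ if $d=2$ and $n^{d-2}$ if $d\ge3$. We then settle the logarithmic factors in multivariate isotonic regression on the lattice: least squares is minimax rate optimal for $d\ge3$, while for $d=2$ it misses the minimax rate by a factor of order exactly $(\log n)^{3/4}$. To identify that rate, we remove the logarithm from the Gao--Wellner entropy bound for monotone functions at the critical exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q=[n_1]\times\dots\times[n_d]$, where $[n]=\{1,\dots,n\}$, be ordered coordinatewise. The \emph{chamber of type $A$} over $Q$ is the cone
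\[
A(Q):=\{x\in\R^Q:x_p\ge x_q\text{ whenever }p\le q\}.
\]
The \emph{chamber of type $B$} and the \emph{orthoscheme} over $Q$ are
\[
B(Q):=A(Q)\cap[0,\infty)^Q\quad\text{and}\quad K(Q):=A(Q)\cap[0,1]^Q.
\]
For $d=1$ these are the Weyl chambers of types $A$ and $B$ and the Schl\"afli orthoscheme of type $B$. Godland and Kabluchko~\cite{GK} used the fact that their tangent cones are products of smaller Weyl chambers to sum conic intrinsic volumes over faces in closed form.

For $d\ge2$, the cone $A(Q)$ is the parameter set of multivariate isotonic regression. Here, to our knowledge, even the order of the mean $\delta(A(Q))$ of the conic intrinsic volumes, the \emph{statistical dimension}, has remained open. Let $Q=[n]^d$ and $N=n^d$. Chatterjee, Guntuboyina and Sen~\cite{CGS} and Han, Wang, Chatterjee and Samworth~\cite{HWCS} proved that $\delta(A(Q))$ lies between the orders $\log^2n$ and $\log^8n$ if $d=2$, and between $n^{d-2}$ and $n^{d-2}\log^8n$ if $d\ge3$. They also placed the minimax risk over $K(Q)$, and the worst-case risk of the least squares estimator $\hat\theta$, between $N^{-1/d}$ and $N^{-1/d}\log^4N$. Smaller powers of the logarithm were obtained in related settings by Han~\cite{Han} and by Pananjady and Samworth~\cite{PS}, and an alternative estimator was analysed by Deng and Zhang~\cite{DZ}. These works leave open whether least squares really loses a logarithm, and what the minimax rate is for $d=2$.

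We close these gaps. Among our results are
\begin{equation}\label{eq:intro1}
\delta(A([n]^d))\asymp\begin{cases}(\log n)^{7/2},&d=2,\\ n^{d-2},&d\ge3,\end{cases}
\end{equation}
and
\begin{equation}\label{eq:intro2}
\sup_{\theta\in K([n]^d)}\frac1N\,\E\|\hat\theta-\theta\|^2\asymp\begin{cases}N^{-1/2}(\log N)^{3/4},&d=2,\\ N^{-1/d},&d\ge3.\end{cases}
\end{equation}
The minimax risk has order $N^{-1/d}$ for all $d\ge2$, so that least squares is suboptimal precisely in the plane. The minimax upper bound for $d=2$ rests on a sharp entropy estimate in the critical case left undecided by Gao and Wellner~\cite{GW}. Formula~\eqref{eq:intro1} is extended to all boxes and to sums over faces in Section~\ref{sec:dim}. The statistical results appear in Section~\ref{sec:risk}, and consequences for compressed sensing and random convex hulls in Section~\ref{sec:cs}.

The product structure exploited in~\cite{GK} persists for $d\ge2$, and we use it to sum over faces. We also work with three particular faces. A face with blocks of geometrically growing size expresses the statistical dimension through widths of orthoschemes. A face with a large antichain of blocks reduces the lower bound for these widths to $d=2$. A face with nearly equal blocks supplies the least favourable signals in~\eqref{eq:intro2}.

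In the plane, we rely on a multiscale estimate. Its exponent $3/4$ is that of the up-right matching problem, solved for uniform random points by Shor~\cite{Shor}, Leighton and Shor~\cite{LS}, and Rhee and Talagrand~\cite{RT}. We prove the Gaussian lattice version that we need, following Shor's construction and Talagrand's ellipsoid method~\cite{Tal}. Dyadic blocks, antichains and products of cones have also been used for isotonic regression in~\cite{Bel,CGS,HWCS}.

\section{Preliminaries}

This section fixes notation and lists the known results that we use. Constants $c,C>0$, and those implicit in $\lesssim$ and $\asymp$, depend only on $d$.

\subsection{Boxes and lower sets}
A \emph{box} is a product of $d$ finite integer intervals, and $|Q|$ is its cardinality. A set $D\subset Q$ is a \emph{lower set} if $q\in D$, $p\in Q$ and $p\le q$ imply $p\in D$. Throughout, $g=(g_p)$ has independent standard Gaussian entries, and $g(D):=\sum_{p\in D}g_p$. Every $x\in K(Q)$ equals $\int_0^1\one_{\{x>s\}}\,ds$, so
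\[
M(Q):=\max_{x\in K(Q)}\langle x,g\rangle=\max_{D\text{ lower set}}g(D).
\]
The \emph{width} of $K(Q)$ is $w(Q):=\E M(Q)$. We also write $w(a_1,\dots,a_d)$ for a box with these side lengths. A lower set remains one when the sides are extended, so $w$ is non-decreasing in each side length.

A \emph{grid partition} $\cR$ of $Q$ is a product of partitions of its sides into intervals. Its \emph{blocks} are indexed by a smaller box, and we order them accordingly. The arrays in $A(Q)$ that are constant on every block form a face $F_\cR$ of $A(Q)$.

\subsection{Conic intrinsic volumes and statistical dimension}
The tangent cone of a polyhedral set $P$ at $\theta\in P$ is
\[
T_\theta(P)=\{v:\theta+\eps v\in P\text{ for some }\eps>0\}.
\]
For a face $F$, we write $T_F(P)$ for its common value on the relative interior of $F$.

Let $T\subset\R^N$ be a polyhedral cone with metric projection $\Pi_T$. Its conic intrinsic volume $\upsilon_k(T)$ is the probability that $\Pi_Tg$ lies in the relative interior of a $k$-face. By~\cite{ALMT},
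\[
\delta(T):=\sum_kk\,\upsilon_k(T)=\E\|\Pi_Tg\|^2,\qquad \|\Pi_Tg\|=\max\{\langle x,g\rangle:x\in T,\ \|x\|\le1\}.
\]
Hence $\delta$ is monotone under inclusion and additive over products. The distribution $(\upsilon_k(T))_k$ has variance at most $2\delta(T)$; see~\cite[Theorem 4.5]{MT}. If $T$ is not a linear subspace and $G$ is a $k\times N$ standard Gaussian matrix with $k\le N$, the conic Crofton formula~\cite{ALMT} reads
\begin{equation}\label{eq:crofton}
\P[\ker G\cap T\ne\{0\}]=2\sum_{i=1,3,\dots}\upsilon_{k+i}(T)=1-2\sum_{i=1,3,\dots}\upsilon_{k-i}(T).
\end{equation}

\subsection{Gaussian maxima}
If $\Phi_1,\dots,\Phi_m$ are $\lambda$-Lipschitz functions of a standard Gaussian vector, then Gaussian concentration gives
\begin{equation}\label{eq:max}
\Var\Phi_i\le\lambda^2\quad\text{and}\quad\E\max_{i\le m}(\Phi_i-\E\Phi_i)^2\lesssim\lambda^2\log(2m).
\end{equation}
In particular, $\E M(Q)^2\le w(Q)^2+|Q|$.

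We also need Talagrand's form of Sudakov's minoration~\cite[Section 2.4]{Tal}. There are absolute constants $c,\kappa>0$ with the following property. Let $X$ be a centred Gaussian process, with distance $(\E(X_s-X_t)^2)^{1/2}$. Let $t_1,\dots,t_m$ have mutual distances at least $a$, and let $H_i$ be a finite non-empty set of points within distance $\kappa a$ of $t_i$. Then
\begin{equation}\label{eq:sudakov}
\E\max_{t\in H_1\cup\dots\cup H_m}X_t\ge ca\sqrt{\log m}+\min_i\E\max_{t\in H_i}X_t.
\end{equation}

\section{Main results}

From now on $d\ge2$. For a box $Q$ with side lengths $n_1\le\dots\le n_d$, put $n_0:=1$ and
\[
P(Q):=n_1\cdots n_{d-2},\qquad L(Q):=\log\frac{2n_{d-1}}{n_{d-2}},\qquad L'(Q):=\log\frac{2n_d}{n_{d-2}}.
\]
For $d=2$ the empty product $P(Q)$ is $1$.

\subsection{Statistical dimensions of chambers and their tangent cones}\label{sec:dim}

\begin{theorem}\label{thm:dim}
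For every box $Q$,
\[
\delta(A(Q))\asymp\delta(B(Q))\asymp P(Q)\,L(Q)^{5/2}\,L'(Q).
\]
\end{theorem}

For an $n_1\times n_2$ matrix with $n_1\le n_2$ this is $(\log2n_1)^{5/2}\log2n_2$. The choice $n_1=1$ gives the order of the harmonic number, the known value for the Weyl chamber of type $A$. Cubes give~\eqref{eq:intro1}.

We turn to tangent cones. For $Q=[n]^d$, $N=n^d$ and $1\le k\le N$ let
\[
\Psi(k):=\begin{cases}k\,(\log(2N/k))^{7/2},&d=2,\\ k^{2/d}N^{1-2/d},&d\ge3.\end{cases}
\]
Let $\mathcal G_j$ be the set of faces $F_\cR$ for which $\cR$ cuts each side into $j$ intervals.

\begin{theorem}\label{thm:faces}
Let $Q=[n]^d$ with $n\ge2$. If $Q$ is partitioned into $k$ boxes and $\theta\in A(Q)$ is constant on each of them, then $\delta(T_\theta(A(Q)))\lesssim\Psi(k)$. Moreover, for $1\le j\le n$,
\[
\sum_{F\in\mathcal G_j}\sum_{k=0}^N k\,\upsilon_k(T_F(A(Q)))\asymp\binom{n-1}{j-1}^d\Psi(j^d).
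\]
\end{theorem}

\subsection{Method of proof of Theorems~\ref{thm:dim} and~\ref{thm:faces}}

Both theorems follow from a product lemma and the next proposition, whose proof is deferred to Sections~\ref{sec:square} and~\ref{sec:boxes}.

\begin{proposition}\label{prop:width}
For every box $Q$ we have $w(Q)\asymp\sqrt{|Q|\,P(Q)}\;L(Q)^{3/4}$.
\end{proposition}

\begin{lemma}\label{lem:product}
Let $\cR$ be a partition of $Q$ into boxes.
\begin{enumerate}
\item[(a)] If $\theta\in A(Q)$ is constant on each $R\in\cR$, then $T_\theta(A(Q))\subset\prod_RA(R)$. For a grid partition, $T_{F_\cR}(A(Q))=\prod_RA(R)$.
\item[(b)] If $x\in B(Q)$, then $x\in\prod_R(\max_Rx)\,K(R)$.
\item[(c)] Let $\cR$ be a grid partition, and let $u_R,h_R\ge0$ satisfy $u_R\ge u_{R'}+h_{R'}$ whenever $R<R'$. Then $\prod_R(u_R\one_R+h_RK(R))\subset B(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone $A(Q)$ is defined by the inequalities $x_p\ge x_q$ for neighbouring sites $p<q$. Its tangent cone at $\theta$ is defined by those that are equalities at $\theta$. These include all the inequalities inside a block. In the relative interior of $F_\cR$ there are no others, since the values strictly decrease along the order of the blocks. This proves (a). Part (b) is clear. In (c), the inequalities inside a block hold by the definition of $K(R)$, and those between blocks hold by assumption.
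\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim} assuming Proposition~\ref{prop:width}]
Write $P,L,L'$ for the values at $Q=[n_1]\times\dots\times[n_d]$. If $x\in A(Q)$, then $x_+\in B(Q)$, the array $x_-$ lies in the reflected copy of $B(Q)$, and $\|x\|^2=\|x_+\|^2+\|x_-\|^2$. The Cauchy--Schwarz inequality gives
\[
\delta(B(Q))\le\delta(A(Q))\le2\delta(B(Q)).
\]
So it is enough to treat $B(Q)$.

\smallskip\noindent\textsc{Step 1: Upper bound.}
Let $a=(a_1,\dots,a_d)$ run over the points of $Q$ whose coordinates are powers of two, and put $v_a=a_1\cdots a_d$. The boxes $R_a=Q\cap\prod_i[a_i,2a_i)$ form a grid partition. The boxes $R_a'=Q\cap\prod_i(a_i/2,a_i]$ are disjoint, and $|R_a'|\ge2^{-d}v_a$.

An array $x\in B(Q)$ is at most $x_a$ on $R_a$ and at least $x_a$ on $R_a'$. Hence $\sum_av_ax_a^2\le2^d\|x\|^2$, and Lemma~\ref{lem:product}(b) yields
\[
\langle x,g\rangle\le\sum_ax_aM(R_a)\le2^{d/2}\|x\|\Big(\sum_a\frac{M(R_a)^2}{v_a}\Big)^{1/2}.
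\]
By~\eqref{eq:max} and Proposition~\ref{prop:width},
\[
\delta(B(Q))\le2^d\sum_a\Big(1+\frac{w(a)^2}{v_a}\Big)\lesssim\sum_{a_1\le\dots\le a_d}a_1\cdots a_{d-2}\Big(\log\frac{2a_{d-1}}{a_{d-2}}\Big)^{3/2},
\]
where $a_0=1$. Sorting $a$ costs a factor $d!$ and preserves the constraints $a_i\le n_i$.

For $d=2$ the last sum is $\lesssim L^{5/2}L'$. For $d\ge3$, fix $a_{d-2}\in(2^{-l-1}n_{d-2},2^{-l}n_{d-2}]$ with $l\ge0$. There are $\lesssim(l+L)(l+L')$ choices of $(a_{d-1},a_d)$, and the logarithm is $\lesssim l+L$. The sums over $a_1,\dots,a_{d-3}$ are geometric. Therefore
\[
\delta(B(Q))\lesssim P\sum_{l\ge0}2^{-l}(l+L)^{5/2}(l+L')\lesssim PL^{5/2}L'.
\]

\smallskip\noindent\textsc{Step 2: Lower bound.}
Let $m=n_{d-2}$, $I=\lfloor\log_2(n_{d-1}/m)\rfloor$ and $J=\lfloor\log_2(n_d/m)\rfloor$, so that $I\le J$. Put $E_0=[m]$ and $E_i=\Z\cap(2^{i-1}m,2^im]$ for $i\ge1$. For $0\le i\le I$ and $0\le j\le J$ consider the blocks
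\[
R_{ij}=[n_1]\times\dots\times[n_{d-2}]\times E_i\times E_j.
\]
Let $D_{ij}\subset R_{ij}$ be a lower set attaining $M(R_{ij})$, and define
\[
x=\sum_{i,j}2^{-(i+j)/2}\big(\one_{R_{ij}}+(\sqrt2-1)\one_{D_{ij}}\big).
\]
Then $x\in B(Q)$ by Lemma~\ref{lem:product}(c), and $\|x\|^2\le2Pm^2(I+1)(J+1)$. By Proposition~\ref{prop:width},
\begin{align*}
\E\langle x,g\rangle&=(\sqrt2-1)\sum_{i,j}2^{-(i+j)/2}w(R_{ij})\\
&\gtrsim Pm\sum_{i,j}(1+\min(i,j))^{3/4}\gtrsim Pm(I+1)^{7/4}(J+1).
\end{align*}
Since $\langle x,g\rangle\le\|x\|\,\|\Pi_{B(Q)}g\|$, we obtain $\delta(B(Q))\gtrsim P(I+1)^{5/2}(J+1)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
By Lemma~\ref{lem:product}(a), $\delta(T_\theta(A(Q)))\le\sum_R\delta(A(R))$, with equality in the relative interior of a face $F_\cR$. For $d=2$, Theorem~\ref{thm:dim} gives $\delta(A(R))\lesssim(3+\log|R|)^{7/2}$. For $d\ge3$ and side lengths $a_1\le\dots\le a_d$, it gives
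\[
\delta(A(R))\lesssim P(R)\big(a_{d-1}a_d/a_{d-2}^2\big)^{1-2/d}\le|R|^{1-2/d},
\]
because $P(R)\le a_{d-2}^{d-2}$. Both bounds are concave in $|R|\ge1$. Jensen's inequality proves the first assertion and the upper bound in the second.

For the lower bound, choose $F\in\mathcal G_j$ uniformly. On each side, the $j$ interval lengths are exchangeable. The first is at most $t=\lfloor n/(2j)\rfloor$ with probability at most $t(j-1)/(n-1)\le1/2$. The sides are independent, so each block contains a cube of side $s=t+1\ge n/(2j)$ with probability at least $2^{-d}$. On this event, extension by zero shows that $\delta(A(R))\ge\delta(B([s]^d))$. Summing over the $j^d$ blocks and applying Theorem~\ref{thm:dim} finishes the proof.
\end{proof}

\subsection{Risk bounds: Isotonic regression and metric entropy}\label{sec:risk}

Let $Q=[n]^d$ with $n\ge2$. We observe $y=\theta+g$ with unknown $\theta\in A(Q)$. The least squares estimator is $\hat\theta=\Pi_{A(Q)}y$.

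\begin{theorem}\label{thm:risk}
The worst-case risk of $\hat\theta$ satisfies~\eqref{eq:intro2}. The minimax risk, with the infimum over all estimators, satisfies
\[
\inf_{\tilde\theta}\sup_{\theta\in K(Q)}\frac1N\,\E\|\tilde\theta-\theta\|^2\asymp N^{-1/d}.
\]
\end{theorem}

The minimax lower bounds are due to~\cite{CGS,HWCS}. The proof of Theorem~\ref{thm:risk} is given in Section~\ref{sec:proofrisk}. For piecewise constant signals, Theorem~\ref{thm:faces} gives the exact adaptation rate.

\begin{corollary}
If $\theta\in A(Q)$ is constant on each of $k$ boxes partitioning $Q$, then $\E\|\hat\theta-\theta\|^2\lesssim\Psi(k)$. For $k=j^d$, the supremum of the risk over all such $\theta$ has order $\Psi(k)$.
\end{corollary}

\begin{proof}
We use the standard argument; see~\cite{Bel}. Let $T=T_\theta(A(Q))$. The error $\Delta=\hat\theta-\theta$ lies in $T$, and the projection property gives
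\begin{equation}\label{eq:basic}
\|\Delta\|^2\le\langle g,\Delta\rangle.
\end{equation}
Hence $\E\|\Delta\|^2\le\delta(T)$. If $\theta$ is replaced by $\lambda\theta$, then for fixed $g$ the error equals $\Pi_Tg$ for all large $\lambda$. Its norm never exceeds $\|g\|$, so the risk tends to $\delta(T)$ as $\lambda\to\infty$. Now apply both parts of Theorem~\ref{thm:faces}.
\end{proof}

Let $\mathcal M_d$ be the class of functions $[0,1]^d\to[0,1]$ that are non-increasing in each variable. Let $\mathcal N(\eps)$ be its covering number in $L^p$. Let $\mathcal N_{[\,]}(\eps)$ be the least number of brackets $\{f:f_1\le f\le f_2\}$ with $\|f_2-f_1\|_p\le\eps$ that cover it. Gao and Wellner~\cite{GW} found the order of $\log\mathcal N$ and $\log\mathcal N_{[\,]}$ for $p\ne d/(d-1)$. At the critical exponent, they proved the lower bound $c\eps^{-d}$ and an upper bound that is larger by a power of $\log(1/\eps)$. We show in Section~\ref{sec:entropy} that their lower bound is sharp.

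\begin{theorem}\label{thm:entropy}
For $p=d/(d-1)$ and all sufficiently small $\eps>0$,
\[
\log\mathcal N(\eps)\asymp\log\mathcal N_{[\,]}(\eps)\asymp\eps^{-d}.
\]
\end{theorem}

These results give orders of magnitude only, and we do not identify leading constants. The estimator that attains the minimax rate for $d=2$ is a search over a net, and we make no claim about its computational cost.

\subsection{Application to compressed sensing and convex hulls}\label{sec:cs}

Let $G$ be a $k\times|Q|$ standard Gaussian matrix with $k\le|Q|$ and columns $X_p\in\R^k$. As in~\cite{GK}, we say that $\theta\in A(Q)$ is \emph{recovered} if it is the only $x\in A(Q)$ with $Gx=G\theta$. The sums $S_D=\sum_{p\in D}X_p$ over lower sets $D$ form a multiparameter analogue of a random walk.

\begin{proposition}
Let $\delta=\delta(T_\theta(A(Q)))$. If $k>\delta$, recovery fails with probability at most $4\delta/(k-\delta)^2$. If $k<\delta$, it succeeds with probability at most $4\delta/(k-\delta)^2$. The same bounds hold with $\delta=\delta(B(Q))$ if recovery is replaced by the event $0\notin\conv\{S_D:D\ne\varnothing\}$.
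\end{proposition}

\begin{proof}
Both events have the form $\ker G\cap T=\{0\}$, with $T=T_\theta(A(Q))$ and $T=B(Q)$, respectively. If $T$ is a linear subspace, the claim is clear. Otherwise, combine~\eqref{eq:crofton} with Chebyshev's inequality and the variance bound $2\delta$.
\end{proof}

Thus, for a monotone $n\times n$ image in the relative interior of a face $F_\cR$, the recovery threshold has order $\sum_R(\log2a_R)^{5/2}\log2b_R$, where $a_R\le b_R$ are the sides of $R$. Likewise, the walk indexed by Young diagrams in an $n\times n$ square absorbs the origin up to a dimension of order $(\log n)^{7/2}$. For an ordinary random walk the corresponding order is $\log n$; see~\cite{KVZ}.

\section{Proofs: Widths, entropy and risk}

\subsection{Proof of Proposition~\ref{prop:width} for squares}\label{sec:square}

Our aim here is the estimate
\begin{equation}\label{eq:square}
w(b,b)\asymp b\,(\log2b)^{3/4}.
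\end{equation}
Let $W$ be white noise on $[0,1]^2$. Divide the square into $b^2$ cells, and let $g_p$ be $b$ times the noise in cell $p$. Lower sets become unions of cells, which we call diagrams. There are at most $4^b$ of them, and $w(b,b)=b\,\E\max_DW(D)$.

To a $1$-Lipschitz function $f$ on $[-1,1]$ with $f(\pm1)=1$ we associate the set
\[
D_f=\{(x,y)\in[0,1]^2:x+y\le f(x-y)\}.
\]
Its indicator is non-increasing in both variables. Up to a null set, each diagram is of this form. Moreover,
\begin{equation}\label{eq:metric}
\E\big(W(D_f)-W(D_{\tilde f})\big)^2=\tfrac12\|f-\tilde f\|_1.
\end{equation}

\smallskip\noindent\textsc{Step 1: Upper bound.}
For a diagram $D=D_f$, expand $f-1$ in the orthonormal basis $\sin(k\pi(u+1)/2)$, $k\ge1$, with coefficients $c_k$. Since $\int f'^2\le2$, we have $\sum k^2c_k^2\le1$. Let $c^{(i)}=(c_k)_{2^i\le k<2^{i+1}}$ and $\alpha_i=2^i\|c^{(i)}\|$ for $i\ge0$. Then $\sum\alpha_i^2\le1$.

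Put $J=\lceil\log_22b\rceil$. For $0\le j\le J$, let $\sigma_j=\sigma_j(D)$ be the least integer power of two that is at least
\[
\max\Big(J^{-1/2},\ \max_i2^{-|i-j|/2}\alpha_i\Big).
\]
Then $\sigma_j\le1$ takes at most $J$ values, $\sigma_{j-1}/\sigma_j\in\{\frac12,1,2\}$, and
\begin{equation}\label{eq:sigma}
\sum_{j=1}^J\sigma_j^2\le4\Big(1+\sum_i\alpha_i^2\sum_j2^{-|i-j|}\Big)\le16.
\end{equation}

Fix $j$ and $\sigma$, and consider the diagrams with $\sigma_j=\sigma$. Their coefficients satisfy
\[
\sum_{i>j}\|c^{(i)}\|^2\le4^{-j}\sigma^2,\qquad\|c^{(i)}\|\le2^{3(j-i)/2}\,2^{-j}\sigma\quad(i\le j).
\]
For $i\le j$, the vector $c^{(i)}$ thus lies in a ball of $\R^{2^i}$ that can be covered by $(3\cdot2^{5(j-i)/2})^{2^i}$ balls of radius $2^{i-j}\,2^{-j}\sigma$. The product of these numbers over $i\le j$ is at most $\exp(C2^j)$. So the diagrams under consideration split into at most $\exp(C2^j)$ classes, each of diameter at most $C2^{-j}\sigma$ in $L^2[-1,1]$.

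Choose one diagram in each class, and let $\pi_jD$ be the representative of $D$. By~\eqref{eq:metric}, the variable $W(D)-W(\pi_jD)$ has variance at most $C2^{-j}\sigma_j(D)$. For $1\le j\le J$ put
\[
Y_j=\max_D\frac{|W(\pi_jD)-W(\pi_{j-1}D)|}{\sqrt{\sigma_j(D)}}.
\]
This maximum involves at most $3J\exp(C2^j)$ centred Gaussian variables, each of variance at most $C2^{-j}$. By~\eqref{eq:max}, $\E Y_j^2\lesssim1+2^{-j}\log2J$.

Two applications of the Cauchy--Schwarz inequality and~\eqref{eq:sigma} give, for all $D$,
\[
W(\pi_JD)-W(\pi_0D)\le\sum_{j=1}^J\sqrt{\sigma_j}\,Y_j\le(16J)^{1/4}\Big(\sum_{j=1}^JY_j^2\Big)^{1/2}.
\]
The right-hand side has expectation $\lesssim J^{3/4}$. By~\eqref{eq:max} again, $\E\max_DW(\pi_0D)\lesssim\sqrt{\log2J}$. Finally, $\E\max_D(W(D)-W(\pi_JD))\lesssim1$, since this maximum involves at most $4^b$ variables of variance at most $C/b$. This proves the upper bound in~\eqref{eq:square}.

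\smallskip\noindent\textsc{Step 2: Lower bound.}
Choosing freely among the $b$ cells of the antidiagonal gives $w(b,b)\ge b/\sqrt{2\pi}$. Fix an even integer $\rho\ge16/\kappa^2$, with $\kappa$ as in~\eqref{eq:sudakov}. We may assume that $J:=\lfloor\log_\rho b\rfloor\ge1$, and we put $\sigma=(8J)^{-1/2}$.

We build a tree of depth $J$, with root $0$, whose nodes are $1$-Lipschitz functions vanishing outside $[-\frac12,\frac12]$. A node $\varphi$ at depth $j$ will be affine on each of the $\rho^j$ equal subintervals of $[-\frac12,\frac12]$ and will satisfy $\int\varphi'^2\le j\sigma^2$.

Let $\varphi$ be such a node, with $j<J$. Call a subinterval \emph{active} if $|\varphi'|\le\frac12$ on it. Since $\int\varphi'^2\le\frac18$, the number $q$ of active subintervals is at least $\rho^j/2$. By the Varshamov--Gilbert bound, there are at least $e^{cq}$ sign vectors $(\tau_I)$, indexed by the active subintervals, with mutual Hamming distances at least $q/4$. The children of $\varphi$ are the corresponding functions
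\[
\varphi+\sigma\sum_{I\text{ active}}\tau_I\operatorname{dist}(\,\cdot\,,\R\setminus I).
\]
They are $1$-Lipschitz because $\sigma\le\frac12$, and affine on the finer subintervals because $\rho$ is even. The derivative of the added term is orthogonal to $\varphi'$, so $\int\varphi'^2$ grows by at most $\sigma^2$.

Consider the process $X_\varphi=W(D_{1+\varphi})$. By~\eqref{eq:metric}, two children of a node at depth $j$ have squared distance at least $a^2:=\sigma\rho^{-j}/32$. A descendant of a child differs from that child by at most $\sigma\rho^{-j-1}$ in the supremum norm. Their squared distance is therefore at most $\sigma\rho^{-j-1}/2\le\kappa^2a^2$. Each level thus contributes at least $c\sqrt\sigma$ in~\eqref{eq:sudakov}, and induction from the leaves gives
\[
\E\max_{\varphi\text{ leaf}}X_\varphi\gtrsim J\sqrt\sigma\asymp J^{3/4}.
\]

It remains to return to the lattice. The cell averages of the indicator of $D_{1+\varphi}$ form an array $x^\varphi\in K([b]^2)$. On each of the $2b-1$ diagonals, at most one entry lies strictly between $0$ and $1$. Hence $X_\varphi-b^{-1}\langle x^\varphi,g\rangle$ has variance at most $2/b$. There are at most $2^{1+\rho+\dots+\rho^{J-1}}\le2^b$ leaves, so~\eqref{eq:max} gives $w(b,b)/b\ge cJ^{3/4}-C$. Together with $w(b,b)\ge b/\sqrt{2\pi}$, this proves~\eqref{eq:square}.\qed

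\subsection{Proof of Proposition~\ref{prop:width} for general boxes}\label{sec:boxes}

We first bound the width of a box in terms of its blocks.

\begin{lemma}\label{lem:block}
Let a grid partition cut $Q$ into $k^d$ translates of a box $R$, with $k$ along each side. Then
\[
w(Q)\le\sqrt{|R|}\,w([k]^d)+Ck^{d-1}\big(w(R)+\sqrt{|R|}\big).
\]
\end{lemma}

\begin{proof}
For a lower set $D$, let $D^-$ be the set of blocks contained in $D$, and $D^+$ the set of blocks meeting $D$. Both are lower sets of $[k]^d$. The set $D^+\setminus D^-$ contains at most one block on each line parallel to $(1,\dots,1)$, hence at most $dk^{d-1}$ blocks. We have
\[
g(D)\le\sum_{R'\in D^-}g(R')+\sum_{R'\in D^+\setminus D^-}M(R').
\]
The maximum of the first sum has expectation $\sqrt{|R|}\,w([k]^d)$. For fixed $(D^-,D^+)$, the second sum has mean at most $dk^{d-1}w(R)$ and is $\sqrt{dk^{d-1}|R|}$-Lipschitz in $g$. A lower set of $[k]^d$ is determined by $k^{d-2}$ planar diagrams, so there are at most $16^{k^{d-1}}$ pairs $(D^-,D^+)$. The claim follows from~\eqref{eq:max}.
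\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:width}]
By monotonicity, we may assume that all side lengths are powers of two.

\smallskip\noindent\textsc{Step 1: $d=2$.}
Let the sides be $b\le b'$. Merging groups of $b'/b$ sites gives $w(b,b')\ge\sqrt{b'/b}\,w(b,b)$. For the converse, use Lemma~\ref{lem:block} with $k=b$, together with Doob's bound $w(1,l)\le2\sqrt l$. By~\eqref{eq:square},
\begin{equation}\label{eq:rect}
w(b,b')\asymp\sqrt{bb'}\,(\log2b)^{3/4}.
\end{equation}

\smallskip\noindent\textsc{Step 2: Upper bound for $d\ge3$.}
Let $m\le b\le b'$ be the three longest sides. Lemma~\ref{lem:block} in dimension three, with blocks of side $2$, gives $w([2k]^3)\le\sqrt8\,w([k]^3)+Ck^2$. Since $\sqrt8<4$, induction yields $w([m]^3)\lesssim m^2$. Now apply the lemma with $k=m$ and blocks of size $1\times(b/m)\times(b'/m)$. By~\eqref{eq:rect},
\[
w(m,b,b')\lesssim m\sqrt{bb'}\,(\log(2b/m))^{3/4}.
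\]
The box $Q$ consists of $P(Q)/m$ slices of this shape, and $M(Q)$ is at most the sum of their maxima. Hence
\[
w(Q)\lesssim P(Q)\sqrt{bb'}\,L(Q)^{3/4}=\sqrt{|Q|P(Q)}\,L(Q)^{3/4}.
\]

\smallskip\noindent\textsc{Step 3: Lower bound for $d\ge3$.}
Cut $Q$ into $P(Q)m^2$ blocks of size $1\times\dots\times1\times(b/m)\times(b'/m)$. Call the sum of the indices of a block its level. There are at most $dm$ levels, so some level $t$ contains at least $P(Q)m/d$ blocks.

Apply Lemma~\ref{lem:product}(c) with $(u_R,h_R)$ equal to $(1,0)$ below level $t$, to $(0,1)$ on it, and to $(0,0)$ above it. This shows that $K(Q)$ contains a translate of the product of the orthoschemes on level $t$. Therefore $w(Q)\ge d^{-1}P(Q)m\,w(b/m,b'/m)$, and~\eqref{eq:rect} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}\label{sec:entropy}

In view of the lower bound in~\cite{GW}, we have to show that $\log\mathcal N_{[\,]}(\eps)\lesssim\eps^{-d}$. We use an adaptive dyadic partition and encode it as a tree, in the manner of Birman and Solomjak~\cite{BS} and Cohen, Dahmen, Daubechies and DeVore~\cite{CDDD}. The logarithm is avoided by counting cubes of all sizes at once.

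Fix $f\in\mathcal M_d$. For a closed dyadic cube $S\subset[0,1]^d$ of side $\ell$, let $\omega_S=\max_Sf-\min_Sf$ and $\xi_S=\ell^{d-1}\omega_S$. For $t>0$ let $\cT_t=\{S:\xi_S>t\}$. This family contains the ancestors of each of its members.

\smallskip\noindent\textsc{Step 1: $|\cT_t|\lesssim1/t$.}
Extend $f$ to $\R^d$ by composing it with the projection onto $[0,1]^d$. The extension is still monotone. Let $e=(1,\dots,1)$. Write points of $[0,1]^d$ as $u+se$, with $u\in U:=[-1,1]^{d-1}\times\{0\}$ and $s\in[0,1]$.

For an interval $I=[s_1,s_2]$ put $\nu_u(I)=f(u+s_1e)-f(u+s_2e)$. Let $\mathcal I_u$ be the finite family of dyadic intervals $I\subset\R$ with $|I|\le1$ and $|I|^{d-1}\nu_u(I)>t/3$.

Suppose that $u+se$ lies in a cube $S\in\cT_t$ of side $\ell$. By monotonicity, $\omega_S\le\nu_u([s-\ell,s+\ell])$. Hence a dyadic interval of length $\ell$ containing $s$, or one of its two neighbours, belongs to $\mathcal I_u$. By Fubini's theorem, the cubes of side $\ell$ in $\cT_t$ have total volume at most $3\ell\int_U|\{I\in\mathcal I_u:|I|=\ell\}|\,du$. Dividing by $\ell^d$ and summing over $\ell$ gives
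\[
|\cT_t|\le3\int_U\sum_{I\in\mathcal I_u}|I|^{1-d}\,du.
\]

Each member of $\mathcal I_u$ contains a minimal one, and the terms along a chain of ancestors decrease geometrically. The minimal members do not overlap. Consequently,
\[
\sum_{I\in\mathcal I_u}|I|^{1-d}\le2\sum_{I\text{ minimal}}|I|^{1-d}\le\frac6t\sum_{I\text{ minimal}}\nu_u(I)\le\frac6t,
\]
which proves the claim.

\smallskip\noindent\textsc{Step 2: The bracket.}
Let $t\le1$. Let $\cT^+$ consist of $[0,1]^d$ and the children of all members of $\cT_t$, so that $|\cT^+|\lesssim1/t$. Its leaves, the cubes in $\cT^+\setminus\cT_t$, tile $[0,1]^d$. For $S\in\cT^+$ of side $\ell$, put
\[
\eta_S=t\ell^{1-d},\qquad k_S=\lfloor\min_Sf/\eta_S\rfloor.
\]
On a leaf we have $\omega_S\le\eta_S$, and hence $k_S\eta_S\le f\le(k_S+2)\eta_S$. Assigning common boundaries by a fixed rule, we obtain a bracket containing $f$. Since $(d-1)p=d$, each leaf contributes $(2t)^p$ to the $p$-th power of its size. So the bracket has size at most $Ct^{1-1/p}=Ct^{1/d}$.

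\smallskip\noindent\textsc{Step 3: Counting brackets.}
The bracket is determined by $\cT^+$ and the integers $k_S$. If $S$ is a child of $S'\in\cT_t$, then $\eta_S=2^{d-1}\eta_{S'}$ and
\[
k_{S'}\eta_{S'}\le\min_Sf\le(k_{S'}+1+\xi_{S'}/t)\,\eta_{S'}.
\]
So the integer $r_S:=k_S-\lfloor2^{1-d}k_{S'}\rfloor$ satisfies $0\le r_S\le2\xi_{S'}/t$. For the root let $r_S:=k_S\le1/t$.

Traverse $\cT^+$ in breadth-first order. For each cube, write one bit indicating whether it is a leaf. Then write $r_S$ in a prefix code using at most $1+2\log_2(1+r_S)$ bits. The resulting word determines the bracket. By Step 1, applied at the thresholds $2^it$, its length is at most
\[
\frac Ct+C\sum_{S'\in\cT_t}\log_2\frac{3\xi_{S'}}t\lesssim\frac1t+\sum_{i\ge0}|\cT_{2^it}|\lesssim\frac1t.
\]
Thus $e^{C/t}$ brackets of size at most $Ct^{1/d}$ cover $\mathcal M_d$. Taking $t=c\eps^d$ proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:risk}}\label{sec:proofrisk}

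Recall that $Q=[n]^d$ and $\Delta=\hat\theta-\theta$. We work with the unnormalised squared error. It suffices to consider large $n$, since for bounded $n$ both risks lie between positive constants.

\smallskip\noindent\textsc{Step 1: Upper bound for least squares.}
Let $\theta\in K(Q)$, and let $z\in K(Q)$ be obtained by truncating the entries of $\hat\theta$ to $[0,1]$. Then $\hat\theta-z\in A(Q)$ and $\|\hat\theta-z\|\le\|\Delta\|$. By~\eqref{eq:basic},
\[
\|\Delta\|^2\le M(Q)-\langle g,\theta\rangle+\|\Delta\|\,\|\Pi_{A(Q)}g\|.
\]
It follows that
\[
\E\|\Delta\|^2\le2w(Q)+\delta(A(Q)).
\]
By Proposition~\ref{prop:width} and Theorem~\ref{thm:dim}, this is $\lesssim n(\log n)^{3/4}$ for $d=2$ and $\lesssim n^{d-1}$ for $d\ge3$.

\smallskip\noindent\textsc{Step 2: The minimax risk.}
Suppose that $K(Q)$ contains a rectangular parallelepiped with $k$ orthogonal edges of length at least $\frac12$. The uniform prior on its vertices shows that the minimax risk is at least $ck$.

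For $d\ge3$, let the entries on the largest level $\{p:p_1+\dots+p_d=t\}$ vary freely in $[0,1]$, with ones below and zeros above. This gives $k\ge n^{d-1}/d$, which matches Step 1 and completes the case $d\ge3$.

For $d=2$, cut each side into $m=\lfloor\sqrt n\rfloor$ intervals of length at least $m$. On block $(i,j)$ take the value $(2m-i-j+\tau_{ij})/(2m)$ with $\tau_{ij}\in[0,1]$. This gives $k=m^2\asymp n$.

For the matching upper bound, view arrays as step functions in $\mathcal M_2$ and apply Theorem~\ref{thm:entropy} with $\eps=n^{-1/2}$. Choose one array from each bracket that contains one. We obtain $\Theta\subset K(Q)$ with $\log|\Theta|\lesssim n$, such that each $\theta\in K(Q)$ has some $x\in\Theta$ with $\|x-\theta\|^2\le n$. If $\tilde\theta$ is a point of $\Theta$ nearest to $y$, then
\[
\|\tilde\theta-\theta\|^2\le n+2\langle g,\tilde\theta-x\rangle\le n+2Z\big(\|\tilde\theta-\theta\|+\sqrt n\big),
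\]
where $Z$ is the maximum modulus of at most $|\Theta|$ standard Gaussian variables. By~\eqref{eq:max}, $\E Z^2\lesssim n$, and so $\E\|\tilde\theta-\theta\|^2\lesssim n$.

\smallskip\noindent\textsc{Step 3: A least favourable signal for $d=2$.}
Let $\Lambda=(\log n)^{3/4}$, $s=\lceil\sqrt{n\Lambda}\rceil$ and $m=\lfloor n/s\rfloor$. Cut each side into $m$ intervals with lengths in $[s,2s]$. By~\eqref{eq:rect}, every block satisfies $w(R)\ge c_1s\Lambda$.

Put $h=c_2\Lambda/s$ with $c_2=\min(c_1/4,1/2)$. Then $h|R|\le w(R)$ and $2mh\le1$. Let $\theta$ equal $h(2m-i-j)$ on block $(i,j)$, so that $\theta\in K(Q)$. Write $\eps^2=\E\|\Delta\|^2$. We estimate $\E\langle g,\Delta\rangle$ from both sides.

The estimator maximises $\langle g,x-\theta\rangle-\frac12\|x-\theta\|^2$ over $x\in A(Q)$. By Lemma~\ref{lem:product}(c), every $x\in\theta+h\prod_RK(R)$ is admissible. Hence
\begin{equation}\label{eq:gain}
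\E\langle g,\Delta\rangle\ge\sum_R\Big(hw(R)-\frac{h^2|R|}2\Big)\ge\frac{c_1}2\,hm^2s\Lambda.
\end{equation}

\smallskip\noindent\textsc{Step 4: Lower bound for least squares for $d=2$.}
By Lemma~\ref{lem:product}(a), the restriction $\Delta_R$ lies in $A(R)$ for every block. Put $\beta_R=\|\Delta_R\|/s$, so that $\sum_R\E\beta_R^2=\eps^2/s^2$.

At most $4m$ blocks touch the boundary of $Q$. For them we use $\langle g,\Delta_R\rangle\le\|\Delta_R\|\,\|\Pi_{A(R)}g\|$. By Theorem~\ref{thm:dim}, their total contribution to $\E\langle g,\Delta\rangle$ is at most $C\eps\sqrt m(\log n)^{7/4}$. For large $n$ this is at most $m\Lambda\eps$.

Now let $R$ be an interior block with index $(i,j)$. Let $R^\pm$ be the blocks with indices $(i\pm1,j\pm1)$, where both signs agree. Every site of $R$ lies above all sites of $R^-$ and below all sites of $R^+$. Since $\hat\theta$ is monotone,
\[
|\Delta|\le2h+\beta_{R^-}+\beta_{R^+}\quad\text{on }R.
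\]
Fix $\eta\in(0,\frac14)$ and let $r=\lceil\eta s\rceil$. Remove a margin of width $r$ from $R$. This leaves a central box $R_0$, and the margin is a disjoint union of four boxes $R_1,\dots,R_4$, each with at most $4\eta s^2$ sites when $n$ is large. Every site of $R_0$ lies between the lower and upper $r\times r$ corner squares of $R$. Therefore
\[
|\Delta|\le\|\Delta_R\|/r\le\beta_R/\eta\quad\text{on }R_0.
\]

For a box $S\subset Q$, let $M^*(S)=2M(S)-g(S)$. This is the maximum of $\langle x,g\rangle$ over $x\in A(S)\cap[-1,1]^S$. By~\eqref{eq:max} and~\eqref{eq:rect}, $\E M^*(S)^2\lesssim|S|\Lambda^2$. The two pointwise bounds give
\[
\langle g,\Delta_R\rangle\le\frac{\beta_R}\eta M^*(R_0)+(2h+\beta_{R^-}+\beta_{R^+})\sum_{l=1}^4M^*(R_l).
\]
Sum over the interior blocks, apply the Cauchy--Schwarz inequality, and add the boundary blocks. We obtain
\[
\E\langle g,\Delta\rangle\le C\eta^{-1}m\Lambda\eps+C\sqrt\eta\,hm^2s\Lambda,
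\]
with $C$ independent of $\eta$. Choose $\eta$ so small that $C\sqrt\eta\le c_1/4$. Comparison with~\eqref{eq:gain} yields $\eps\gtrsim hms\asymp n\Lambda/s$. Thus $\eps^2\gtrsim n\Lambda=n(\log n)^{3/4}$, which completes the proof.\qed

\end{document}
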